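\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Compactly supported Euler flows]{Smooth compactly supported Euler flows with vortex layers concentrated near curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study steady planar and axisymmetric Euler flows in which the moving fluid is separated from fluid at rest by a layer of thickness $\eps$ around a closed curve. The linearized equation contains a singular potential concentrated near the curve, and the speed profile is its half-bound state. Using this resonance, we prove that every nondegenerate steady vortex sheet with stagnant exterior is a limit of $C^\infty$ steady flows with compact support. In the plane we obtain compactly supported $C^\infty$ flows that are not locally radial. In space we obtain compactly supported $C^\infty$ flows that are not localizable. A single integral identity decides which columnar vortices with one sense of rotation are limits of thin compactly supported rings.
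\end{abstract}

\maketitle

\section{Introduction}

Steady flows of an ideal fluid that occupy a bounded region, while the rest of the fluid does not move, are the most localized solutions of the equations
\begin{equation}\label{Euler}
 (u\cdot\nabla)u+\nabla p=0,\qquad \dv u=0.
\end{equation}
Bounded weak solutions of \eqref{Euler} are abundant \cite{CS}. Smooth solutions with compact support are scarce, and the known ones have a very special structure.

In the plane, every radial stream function with compact support gives such a flow, and so does a sum of radial flows with disjoint supports. These flows are called \emph{locally radial}, and all their streamlines are circles. Rigidity theorems force radial symmetry under a sign condition on the vorticity \cite{GPSY} or conditions on the stagnation set \cite{HN,Ruiz1}. Examples that are not locally radial, with discontinuous vorticity, were found in \cite{GPS,EFRS}. The strongest result known to us is due to Enciso, Fern\'andez and Ruiz \cite{EFR}, who constructed examples of class $C^k$ for each finite $k$. Their flows depend on $k$, and the construction does not reach $C^\infty$.

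In space there are no nontrivial compactly supported Beltrami fields \cite{Nad}, and no such smooth axisymmetric flows without swirl \cite{JX}. The first smooth example was found by Gavrilov \cite{Gav}; see also Constantin, La and Vicol \cite{CLV}. It satisfies
\begin{equation}\label{Localizable}
 u\cdot\nabla p=0.
\end{equation}
Flows with this property are called \emph{localizable}, because they remain steady after multiplication by a cutoff function of $p$. Dom\'inguez-V\'azquez, Enciso and Peralta-Salas \cite{DEP} constructed compactly supported flows without \eqref{Localizable}, but their velocity jumps across a torus.

The aim of this paper is to answer two questions which, to our knowledge, have remained open. Is there a compactly supported $C^\infty$ steady flow in $\R^2$ that is not locally radial? Is there one in $\R^3$ that is not localizable? Both answers are affirmative. They follow from a general theorem that replaces a vortex sheet by a thin smooth layer.

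The mechanism comes from Golovaty's study \cite{Gol} of Schr\"odinger operators with potentials of size $\eps^{-2}$ in the $\eps$-neighbourhood of a curve. In general such a layer becomes a Dirichlet wall as $\eps\to0$. The exception occurs when the transversal operator has a bounded solution $h$ at zero energy, a \emph{half-bound state}. Solutions in the layer are then multiples of $h$ to leading order. Multiplying the equation by $h$ and integrating across the layer yields the conditions
\begin{equation}\label{Gol}
 \phi^+=\theta\phi^-,\qquad
 \theta\,\partial_\nu\phi^+-\partial_\nu\phi^-=\big(\tfrac12(\theta^2-1)\varkappa+\mu\big)\phi^-.
\end{equation}
Here $\theta=h(+\infty)/h(-\infty)$, $\varkappa$ is the signed curvature, and $\mu$ comes from the next term of the potential. A thin vortex layer is always resonant in this sense, and $h$ is its speed profile. Fluid at rest on one side corresponds to the limiting value $\theta=0$. We use $h$ in the same way as in \cite{Gol}, but in the nonlinear equation.

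A $C^\infty$ flow needs a profile that vanishes to infinite order. The equation is then infinitely degenerate at the edge of the support, and the natural estimates lose derivatives. We avoid this loss by letting the radius of analyticity along the streamlines first grow and then shrink across the layer. Norms with a variable radius are familiar from the Cauchy--Kovalevskaya theorem \cite{Nis} and from time-dependent vortex sheets and layers \cite{DR,CLS}. The use of streamlines as coordinate lines is classical \cite{DJ}, and the form of our cutoff is modelled on \cite{Gav}. The discontinuous flows to which we apply the theorem are close to those of \cite{Ruiz2,Wh} in the plane and of \cite{DEP} in space. We construct them again because we need their nondegeneracy.

\section{Statement of Problem and Main Results}

Let $x=(x_1,x_2)$, $\tau\ge0$ and $r=1+\tau x_1$. In the region $r>0$ we consider the system
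\begin{equation}\label{Reduced}
 \dv(r\bar u)=0,\qquad (\bar u\cdot\nabla)\bar u+\nabla p=\tau r^{-1}u_3^2\,e_1,\qquad \bar u\cdot\nabla(ru_3)=0
\end{equation}
for $u=(\bar u,u_3)$, $\bar u=(u_1,u_2)$. For $\tau=0$ and $u_3=0$ this is \eqref{Euler} in the plane. For $\tau>0$ it is \eqref{Euler} for axisymmetric fields: $r/\tau$ is the distance from the axis, $x_2$ is the axial coordinate and $u_3$ is the swirl. Given smooth functions $B$ and $F$, the formulas
\begin{equation}\label{Ansatz}
 \bar u=\frac{(-\psi_{x_2},\psi_{x_1})}{r},\qquad u_3=\frac{F(\psi)}r,\qquad
 p=B(\psi)-\frac{|\nabla\psi|^2+F(\psi)^2}{2r^2}
\end{equation}
define a solution of \eqref{Reduced} whenever $\psi$ solves the Grad--Shafranov equation
\begin{equation}\label{GS}
 \dv(r^{-1}\nabla\psi)=\Xi_\psi(x,\psi),\qquad \Xi=rB(\psi)-\frac{F(\psi)^2}{2r}.
\end{equation}
We allow $B$ and $F$ to depend smoothly on a parameter $\lambda\in\R^d$.

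Let $\Omega$ be a bounded Jordan domain with $\overline\Omega\subset\{r>0\}$, real-analytic boundary $\gamma$ and outer normal $\nu$. We call $(\Omega,\psi_0)$ a \emph{sheet flow} if $\psi_0\in C^\infty(\overline\Omega)$ solves \eqref{GS} for $\lambda=0$ and
\begin{equation}\label{Sheet}
 \psi_0=0,\qquad q:=\partial_\nu\psi_0>0,\qquad p=0\qquad\text{on }\gamma .
\end{equation}
The fields \eqref{Ansatz}, extended by zero, then form a weak solution $(u_0,p_0)$ with a vortex sheet on $\gamma$.

Fix a finite group $G$ of isometries of the plane that preserve $r$, $\Omega$ and $\psi_0$. The subscript $G$ marks spaces of invariant real functions. Set $\cL=\dv(r^{-1}\nabla\,\cdot\,)-\Xi_{\psi\psi}(x,\psi_0)$, and assume that
\begin{itemize}
\item[(N1)] the problem $\cL\phi=0$ in $\Omega$, $\phi=0$ on $\gamma$, has no nonzero invariant solution.
\end{itemize}
Given an invariant function $\xi$ on $\gamma$ and $\dot\lambda\in\R^d$, let $\phi$ be the invariant solution of $\cL\phi=\dot\lambda\cdot\partial_\lambda\Xi_\psi$ with $\phi=-q\xi$ on $\gamma$. We write
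\begin{equation}\label{DefT}
 \cT(\xi,\dot\lambda)=-\frac q{r^2}\big(\partial_\nu\phi+\xi\,\partial_\nu^2\psi_0\big)
 +\frac{2\tau B\nu_1}{r}\,\xi+\dot\lambda\cdot\partial_\lambda\Big(B-\frac{F^2}{2r^2}\Big)\quad\text{on }\gamma .
\end{equation}
This is the first variation of the boundary pressure when $\gamma$ is displaced by $\xi\nu$ and the parameter by $\dot\lambda$. The sheet flow is \emph{nondegenerate} if (N1) holds and
\begin{itemize}
\item[(N2)] the operator $\cT\colon H^{7/2}_G(\gamma)\times\R^d\to H^{5/2}_G(\gamma)$ is onto.
\end{itemize}

\begin{thm}\label{ThmSmooth}
Let $(\Omega,\psi_0)$ be a nondegenerate sheet flow. For all small $\eps>0$ there is a $C^\infty$ solution $(u_\eps,p_\eps)$ of \eqref{Reduced} with the following properties.

(i) The support of $u_\eps$ is the closure of a Jordan domain $\Omega_\eps$ with real-analytic boundary, and $p_\eps=0$ outside $\Omega_\eps$.

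(ii) The domain $\Omega_\eps$ consists of a core $\Omega'_\eps$ and a layer $\omega_\eps$. In the layer $\bar u_\eps\ne0$, and the streamlines of $\bar u_\eps$ are closed invariant curves at Hausdorff distance at most $C\eps$ from $\gamma$. In the core the flow is given by \eqref{Ansatz} with a stream function $\psi_\eps$ and a parameter $\lambda_\eps$ such that
\[
 \|\psi_\eps-\psi_0\|_{C^2(\overline{\Omega'_\eps})}+|\lambda_\eps|\le C\eps ,
\]
where $\psi_0$ is extended smoothly across $\gamma$.

(iii) $\|u_\eps-u_0\|_{L^2}\le C\eps^{1/2}$ and $\sup|p_\eps-p_0|\le C\eps$.
\end{thm}

\begin{thm}\label{ThmPlane}
For every integer $m\ge6$ there is a solution $u\in C_0^\infty(\R^2;\R^2)$ of \eqref{Euler} that is not locally radial. Its support is a closed Jordan domain with real-analytic boundary and the symmetries of a regular $m$-gon. A one-sided neighbourhood of this boundary is filled by closed streamlines, none of which is a circle.
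\end{thm}

Let $(\rho,\vartheta)$ be polar coordinates in the $x$-plane. A \emph{column} is a field $\bar u=V(\rho)e_\vartheta$, $u_3=W(\rho)$ that belongs to $L^2(\R^2)$ and vanishes for $\rho>1$. We say that a column \emph{can be bent} if there are positive numbers $\tau_j\to0$ and $C^\infty$ solutions $u_j$ of \eqref{Reduced} with $\tau=\tau_j$ that are supported in $\{|x|\le2\}$ and converge to the column in $L^2(\R^2)$. Each $u_j$ is a compactly supported smooth steady flow in $\R^3$, a ring of radius about $1/\tau_j$.

\begin{thm}\label{ThmSpace}
(i) A column with $V\ge0$ can be bent if and only if
\begin{equation}\label{Tension}
 \int_0^1W^2\rho\,d\rho=\frac12\int_0^1V^2\rho\,d\rho .
\end{equation}

(ii) In this case the flows $u_j\in C_0^\infty(\R^3;\R^3)$ can be chosen so that the support of $u_j$ is a solid torus with real-analytic boundary, $u_j$ has no zeros inside this torus, and $u_j\cdot\nabla p_j\not\equiv0$.
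\end{thm}

\begin{rem}
Near its central circle, Gavrilov's flow satisfies the pointwise relation $W^2=V^2/2$ to leading order. Theorem~\ref{ThmSpace} shows that only the integral of this relation is an obstruction. Our flows in $\R^3$ are still axisymmetric, and we make no claim about flows without this symmetry.
\end{rem}

\section{Preliminaries}

Let $(\Omega,\psi_0)$ be a sheet flow that satisfies (N1). Take smooth coordinates $(y,s)$ near $\gamma$ such that $s$ runs over a circle $S$, $\gamma=\{y=0\}$, $y>0$ outside $\Omega$, and $G$ acts on $s$ only. For a small function $g$ on $S$, let $\Omega_g$ be the domain bounded by $\gamma_g=\{y=g(s)\}$.

\begin{prop}\label{PropCore}
For small $(g,\lambda)\in H^{7/2}_G(S)\times\R^d$, equation \eqref{GS} has an invariant solution $\psi\in H^4(\Omega_g)$ close to $\psi_0$ that vanishes on $\gamma_g$ and satisfies (N1). The map $(g,\lambda)\mapsto p|_{\gamma_g}\in H^{5/2}_G(S)$ is smooth. It also depends smoothly on $\tau$, if $G$ preserves $x_1$. At every point where $\psi$ defines a sheet flow, its derivative is the operator \eqref{DefT} of that flow, with $\xi$ equal to the normal component of the displacement.
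\end{prop}

\begin{proof}
Extend $g$ linearly and equivariantly to $\tilde g\in H^4(\Omega)$, supported near $\gamma$. The map $\Phi_g\colon(y,s)\mapsto(y+\tilde g,s)$ is a $C^2$ diffeomorphism of $\overline\Omega$ onto $\overline{\Omega_g}$. The space $H^2(\Omega)$ is an algebra on which smooth functions act smoothly. Hence the pull-back of \eqref{GS} is a smooth equation with values in $H^2_G(\Omega)$ for the unknown $\psi\circ\Phi_g\in H^4_G\cap H^1_0$. Its linearization is $\cL$, which is invertible by (N1). The implicit function theorem gives $\psi$, and invertibility persists. The boundary pressure is a smooth function of the traces of $\psi\circ\Phi_g$, $\Phi_g$ and their first derivatives, which lie in $H^{5/2}$.

The derivative of $\psi$ at a fixed point $x$ is the function $\phi$ in \eqref{DefT}. Differentiating the last formula in \eqref{Ansatz} along the moving boundary, and using $q^2+F^2=2r^2B$, we obtain \eqref{DefT}. Tangential displacements do not contribute, since $p=0$ on the boundary.
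\end{proof}

We now choose special coordinates. The function $q=(2r^2B(0)-F(0)^2)^{1/2}$ is analytic on $\gamma$. Parametrize $\gamma$ counterclockwise by $x=X(s)\in\mathbb C$, where $ds=q\,d\ell$ and $\ell$ is arc length. Continue $X$ holomorphically and put $x=X(s-iy)$. These coordinates are conformal, and
\[
 \Lambda:=|\nabla y|^2=|\nabla s|^2,\qquad \Lambda=q^2\ \text{ on }\gamma .
\]
The group $G$ acts by maps $s\mapsto\pm s+\mathrm{const}$. We write $w=1/r$ and $w_0(s)=w(0,s)$, and we normalize the boundary pressure by
\begin{equation}\label{DefP}
 \cP(g,\lambda)=\frac{rp}{w_0\Lambda}\Big|_{\gamma_g},\qquad T=D\cP(0,0).
\end{equation}
Thus $T(g,\lambda)=r^2q^{-2}\,\cT(g/q,\lambda)$. Fourier series on $S$ are written as $\sum_n g_ne^{ins}$, with $n\in(2\pi/|S|)\mathbb Z$, and $|D|$ is the multiplier $|n|$.

\begin{prop}\label{PropSymbol}
We have $T(g,0)=|D|g+Kg$, where $K$ is bounded on $H^{5/2}_G(S)$.
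\end{prop}

\begin{proof}
By \eqref{DefT}, $T(g,0)$ differs from $-\phi_y|_{y=0}$ by a smooth multiple of $g$. Here $\cL\phi=0$ and $\phi=-g$ on $\gamma$, so $\|\phi\|_{H^3}\le C\|g\|_{H^{5/2}}$. The function $\phi+\sum g_ne^{|n|y+ins}$ vanishes on $\gamma$. Near $\gamma$ it is bounded in $H^3$, and its Laplacian in $H^2$, by $C\|g\|_{H^{5/2}}$. By boundary regularity it obeys the same bound in $H^4$ on a smaller collar. Taking the trace of its $y$-derivative gives $\|\phi_y+|D|g\|_{H^{5/2}}\le C\|g\|_{H^{5/2}}$.
\end{proof}

Suppose in particular that $\tau=0$, $\Omega$ is the unit disc, and $\psi_0$ is radial with $\psi_0'=V$. Let $\chi_n(\rho)\cos n\vartheta$ solve $\cL\phi=0$, with $\chi_n\sim\rho^n$ at the origin. Then, for the modes allowed by $G$,
\begin{equation}\label{Radial}
 \cT(\cos n\vartheta,0)=\mu_n\cos n\vartheta,\qquad
 \mu_n=q^2\Big(\frac{\chi_n'(1)}{\chi_n(1)}-\frac{V'(1)}{V(1)}\Big),
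\end{equation}
and $\mu_n=q^2n+O(1)$ by Proposition~\ref{PropSymbol}.

We also need the following case of a theorem of Kinderlehrer and Nirenberg \cite{KN}. Suppose that $\gamma$ is of class $C^2$, that $\psi_0\in C^2(\overline\Omega)$ satisfies \eqref{GS} and \eqref{Sheet}, and that $B$ and $F$ are analytic near $0$. Then $\gamma$ is analytic, and consequently $(\Omega,\psi_0)$ is a sheet flow.

\section{Formal Asymptotics}

Fix a nonincreasing function $h\in C^\infty(\R)$ such that $h=1$ on $(-\infty,1]$, $h>0$ on $(-\infty,2)$, $h=0$ on $[2,\infty)$, and $h(\zeta)=e^{-1/(2-\zeta)}$ for $\zeta<2$ close to $2$. We put
\[
 h_\eps(t)=h(t/\eps),\qquad a=h_\eps^2,\qquad I=[0,2\eps].
\]

\subsection{The zero-energy resonance}
This subsection motivates the construction and is not used in the proofs. Consider a planar flow whose speed near $\gamma$ is approximately $qh(y/\eps)$. To leading order, the linearization of \eqref{GS} in the layer is a multiple of
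\[
 -\partial_y^2-\partial_s^2+\eps^{-2}Q(y/\eps),\qquad Q=h''/h .
\]
The potential is resonant, with half-bound state $h$ and $\theta=0$. As in \cite{Gol}, we look for perturbations in the form $\phi=-h_\eps v$ and multiply the equation by $h_\eps$. The potential disappears, and what remains is $\partial_y(av_y)+av_{ss}$. Integration across the layer then leaves, in the limit, the condition $\cT(\xi,0)=0$. If $\varkappa>0$ for convex curves, it reads
\[
 \partial_\nu\phi=\big(B'(0)/q-\varkappa\big)\phi .
\]
This is a Robin condition with a curvature term, of the type \eqref{Gol} with $\theta=0$. The factor $v$ is the displacement of the streamlines, which suggests taking this displacement as the unknown in the nonlinear problem too.

\subsection{Equations in the layer}
The computation in this subsection is exact. We label the streamlines by $t\in I$ and write them as $y=t+v(t,s)$. In the layer we set $\psi=\int_0^th_\eps$, and we replace $B$ and $F$ by $a(t)B(t)$ and $h_\eps(t)F(t)$. For $t<2\eps$ these are smooth functions of $\psi$, and for $t\le\eps$ nothing has been changed. Regarding $t$ as a function of $x$, we find that \eqref{Ansatz} becomes
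\begin{equation}\label{LayerFlow}
\begin{gathered}
 u=\frac{h_\eps(t)}{r}\big(-t_{x_2},\,t_{x_1},\,F(t)\big),\qquad p=a(t)\hat p,\\
 \hat p=B(t)-\frac{|\nabla t|^2+F(t)^2}{2r^2}.
\end{gathered}
\end{equation}
Equation \eqref{GS} is the Euler--Lagrange equation of $\int(\frac12w|\nabla\psi|^2+\Xi)\,dx$. In the variables $(t,s)$ this functional equals
\[
 \iint a(t)\Big(\frac{w(1+y_s^2)}{2y_t}+b\,y_t\Big)dt\,ds,\qquad b(y,s,t)=\frac{\Xi(x,t)}{\Lambda}.
\]
Variations of $\psi$ and $y$ correspond through $\delta\psi=-h_\eps\,\delta y/y_t$. Hence, for smooth $y$ with $y_t>0$ and $0<t<2\eps$, equation \eqref{GS} is equivalent to
\begin{equation}\label{EL}
 w_0\,\partial_t(aP)+a\,\partial_s\Big(\frac{wy_s}{y_t}\Big)=a\Big(\frac{w_y(1+y_s^2)}{2y_t}+b_y\,y_t\Big),
\end{equation}
where
\begin{equation}\label{DefLayerP}
 P=\frac1{w_0}\Big(b-\frac{w(1+y_s^2)}{2y_t^2}\Big)=\frac{r\hat p}{w_0\Lambda}.
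\end{equation}
Solving \eqref{DefLayerP} for $y_t$ gives
\[
 y_t=\Theta:=\Big(\frac{w(1+v_s^2)}{2(b-w_0P)}\Big)^{1/2}.
\]
We therefore arrive at the system
\begin{equation}\label{System}
 v_t=P+N_1,\qquad (aP)_t=a\big(-v_{ss}+\partial_sN_2+N_3\big),
\end{equation}
in which
\begin{gather*}
 N_1=\Theta-1-P,\qquad N_2=v_s\Big(1-\frac{w}{w_0\Theta}\Big),\\
 N_3=\frac1{w_0}\Big(\frac{w_y(1+v_s^2)}{2\Theta}+b_y\Theta-\frac{w_0'\,w\,v_s}{w_0\Theta}\Big).
\end{gather*}

Let $B_0$, $F_0$ be the values of $B$, $F$ at $t=0$, $\lambda=0$, and put
\[
 z'=\big(t,\ B(t)-B_0,\ F(t)-F_0,\ v\big),\qquad z=(z',v_s,P).
\]
The $N_j$ are functions of $(s,z)$ that do not depend on $\eps$ and are holomorphic in a complex neighbourhood of $S\times\{0\}$. Condition \eqref{Sheet} says that $b=w_0/2$ at $z'=0$. Hence $\Theta=(1+v_s^2)^{1/2}(1-2P)^{-1/2}$ at $z'=0$. It follows that
\begin{equation}\label{Structure}
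 N_1=c(s)\cdot z'+\tilde N_1,\qquad \tilde N_1=O(|z|^2),\qquad N_2=O(|z|^2),
\end{equation}
with an analytic vector $c(s)$. The singular coefficient $a'/a$ enters only through the linear term $(aP)_t$.

\section{Proof of Main Results}

Throughout, $C$ denotes constants independent of $\eps\in(0,1)$ and of the frequency $n$. Define
\[
 \sigma(t)=t/2\quad\text{on }[0,\eps],\qquad \sigma(t)=(3\eps-t)/4\quad\text{on }[\eps,2\eps].
\]
Let $\cA^k$ be the space of functions $f=\sum f_n(t)e^{ins}$ with $f_n\in C(I)$ and finite norm
\[
 \|f\|_k=\Big(\sum_n(1+|n|)^{2k}(f_n^*)^2\Big)^{1/2},\qquad f_n^*=\max_{t\in I}e^{|n|\sigma(t)}|f_n(t)| .
\]
Since $\sigma\ge0$, we have $(f\tilde f)^*_n\le\sum_mf_m^*\tilde f^*_{n-m}$. For $k>1/2$ the space $\cA^k$ is therefore an algebra embedded in $C(I\times S)$, with constants independent of $\eps$.

Suppose that $N(s,z)=\sum N_\alpha(s)z^\alpha$ is bounded and holomorphic for $|\operatorname{Im}s|<\delta_1$, $|z_i|<\delta_1$. Since $\sigma\le\eps/2$, Cauchy's estimates give $\|N_\alpha\|_k\le C\delta_1^{-|\alpha|}$ for $\eps<\delta_1$. Thus $z\mapsto N(\cdot,z)$ is bounded and Lipschitz on a fixed ball of $\cA^k$, uniformly in $\eps$. If $N=O(|z|^2)$, then on the ball of radius $\delta$ it is bounded by $C\delta^2$ and has Lipschitz constant at most $C\delta$.

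\begin{lem}\label{LemLinear}
There is an even Fourier multiplier $Z_\eps$, with $0\le Z_\eps(n)\le2\eps n^2$, for which the following holds. The problem
\[
 v_t=P+f_1+f_2,\qquad (aP)_t=a(-v_{ss}+\partial_sf_3+f_4),\qquad v(0,\cdot)=g
\]
has a solution that depends linearly on the data and satisfies
\[
 \|v\|_{7/2}+\|P\|_{5/2}\le C\big(\|g\|_{H^{7/2}}+\cE\big),\qquad
 \|P(0,\cdot)+Z_\eps g\|_{H^{5/2}}\le C\cE,
\]
where $\cE=\eps\|f_1\|_{7/2}+\|f_2\|_{5/2}+\|f_3\|_{5/2}+\eps\|f_4\|_{5/2}$. The solution operator preserves reality and commutes with the maps $s\mapsto\pm s+\mathrm{const}$, where $f_3$ changes sign under reflections.
\end{lem}

\begin{proof}
Fix a frequency. The homogeneous equations depend only on $n^2$, so we take $n\ge0$ and drop the subscript. We have to solve
\begin{equation}\label{Mode}
 v'=P+\alpha,\qquad (aP)'=a(n^2v+\beta),\qquad v(0)=g,
\end{equation}
where $\alpha$ and $\beta$ are the $n$-th coefficients of $f_1+f_2$ and $\partial_sf_3+f_4$.

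Since $a$ is nonincreasing, the Volterra equation
\[
 \varphi(t)=1+n^2\int_t^{2\eps}\!\!\int_{t'}^{2\eps}\frac{a(t'')}{a(t')}\,\varphi(t'')\,dt''dt'
\]
has a bounded kernel. Its solution is positive and nonincreasing, and $(a\varphi')'=n^2a\varphi$. The function $Z=-\varphi'/\varphi$ satisfies
\[
 0\le Z(t)\le n^2(2\eps-t),\qquad (aZ)'=a(Z^2-n^2).
\]
We set $Z_\eps(n)=Z(0)$.

Consider $m_\pm=a(n\varphi\mp\varphi')$. We have
\[
 m_\pm'=na'\varphi\mp nm_\pm\le\mp nm_\pm .
\]
Hence $e^{-nt}m_-$ is nonincreasing. It vanishes at $t=2\eps$, so $m_-\ge0$, that is, $Z\le n$. Therefore $na\varphi\le m_+\le2na\varphi$, and the inequality for $m_+$ gives
\begin{equation}\label{Decay}
 \frac{a(t')\varphi(t')}{a(t)\varphi(t)}\le2e^{-n(t'-t)},\qquad t\le t'.
\end{equation}
For $n=0$ this is obvious. Since $|\sigma'|\le1/2$, it follows that
\begin{equation}\label{Back}
 e^{n(\sigma(t)-\sigma(t'))}\,\frac{a(t')\varphi(t')}{a(t)\varphi(t)}\le2e^{-n(t'-t)/2},\qquad t\le t'.
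\end{equation}
On $[0,\eps]$ we have $a=1$ and $\sigma'=1/2$, and \eqref{Decay} applies to $\varphi$ itself. On $[\eps,2\eps]$ we have $\sigma'=-1/4$, and we use only that $\varphi$ does not increase. Combining the two intervals, we get
\begin{equation}\label{Forward}
 e^{n(\sigma(t)-\sigma(t'))}\,\frac{\varphi(t)}{\varphi(t')}\le2e^{-n(t-t')/4},\qquad t'\le t.
\end{equation}

Now define
\begin{gather*}
 Y(t)=-\int_t^{2\eps}\frac{a(t')\varphi(t')}{a(t)\varphi(t)}\,(\beta+Z\alpha)(t')\,dt',\\
 v(t)=\frac{\varphi(t)}{\varphi(0)}\,g+\int_0^t\frac{\varphi(t)}{\varphi(t')}\,(Y+\alpha)(t')\,dt',\qquad P=Y-Zv .
\end{gather*}
These functions are continuous on $I$. They satisfy $(aY)'=a(ZY+\beta+Z\alpha)$ and $v'=-Zv+Y+\alpha$, which together with the equation for $Z$ gives \eqref{Mode}.

Put $\eps_n=\eps/(1+\eps n)$. From \eqref{Back}, \eqref{Forward} and $Z\le n$ we obtain
\[
 Y^*\le C\eps_n(\beta^*+n\alpha^*),\qquad v^*\le2|g|+C\eps_n(Y^*+\alpha^*),\qquad P^*\le Y^*+nv^* .
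\]
Moreover $P(0)+Z_\eps(n)g=Y(0)$. We use $\eps_n\le\eps$ for the contributions of $f_1$ and $f_4$, and $(1+n)\eps_n\le1$ for those of $f_2$ and $f_3$. Summation over the frequencies proves both estimates. The last assertion is clear from the formulas.
\end{proof}

\begin{lem}\label{LemLayer}
There are $\delta_0>0$ and $C$ with the following property. Let $\eps\le\delta\le\delta_0$, $g\in H^{7/2}_G(S)$ and $\|g\|_{H^{7/2}}+|\lambda|\le\delta$. Then \eqref{System} has a real invariant solution with $v(0,\cdot)=g$ and $\|v\|_{7/2}+\|P\|_{5/2}\le C\delta$. Moreover
\[
 P(0,\cdot)=-Z_\eps g+R_\eps(g,\lambda),\qquad \|R_\eps(g,\lambda)\|_{H^{5/2}}\le C(\eps+\delta^2),
\]
and $R_\eps$ has Lipschitz constant at most $C\delta$ on this set of $(g,\lambda)$.
\end{lem}

\begin{proof}
Given a real invariant pair $(v,P)$ with $\|v\|_{7/2}+\|P\|_{5/2}\le C_1\delta$, apply Lemma~\ref{LemLinear} with
\[
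 f_1=c\cdot z',\qquad f_2=\tilde N_1,\qquad f_3=N_2,\qquad f_4=N_3 .
\]
The first three components of $z'$ depend only on $t$ and $\lambda$. They are $O(\eps+|\lambda|)$ and Lipschitz in $\lambda$. Hence $\|z'\|_{7/2}+\|z\|_{5/2}\le C(1+C_1)\delta$.

By \eqref{Structure} we have $\cE\le C'\eps+C''\delta^2$ once $\delta_0$ is small. The constant $C'$ is a bound for $N_3$ on a fixed ball and does not depend on $C_1$, while $C''$ may depend on it. If $(v,P,\lambda)$ is changed, the quantity $\cE$ formed from the differences of the $f_j$ is at most $C''\delta$ times the size of the change.

Choose $C_1$ large, and then $\delta_0$ small. The resulting map is a contraction of the ball into itself, and its fixed point is Lipschitz in $(g,\lambda)$ with a uniform constant. The second estimate of Lemma~\ref{LemLinear}, applied to the solution and to the difference of two solutions, gives the bounds for $R_\eps$.
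\end{proof}

\subsection{Proof of Theorem~\ref{ThmSmooth}}
We first make the pressures of the core and of the layer agree on $\gamma_g$. By \eqref{DefP}, \eqref{DefLayerP} and Lemma~\ref{LemLayer}, this means
\begin{equation}\label{Match}
 \cP(g,\lambda)+Z_\eps g=R_\eps(g,\lambda).
\end{equation}
By (N2), the operator $T$ has a bounded right inverse $f\mapsto(E_1f,E_2f)$. Let $M_\eps$ be the multiplier
\[
 M_\eps(n)=\frac{1+|n|}{1+|n|+Z_\eps(n)},\qquad 0<M_\eps\le1,\qquad 1-M_\eps(n)\le2\eps|n| .
\]
We look for a solution in the form $g=M_\eps E_1f$, $\lambda=E_2f$, with $f\in H^{5/2}_G(S)$. Proposition~\ref{PropSymbol} gives
\[
 T(g,\lambda)+Z_\eps g=f+(K-1)(M_\eps-1)E_1f ,
\]
and the last operator has norm $O(\eps)$ on $H^{5/2}_G$. Thus \eqref{Match} becomes
\[
 f=R_\eps(g,\lambda)-(\cP-T)(g,\lambda)-(K-1)(M_\eps-1)E_1f .
\]
On the ball $\|f\|_{H^{5/2}}\le c_*\eps$ we use Lemma~\ref{LemLayer} with $\delta$ a fixed multiple of $c_*\eps$. The right-hand side is bounded by $C\eps+C(c_*)\eps^2$, with $C$ independent of $c_*$, and has Lipschitz constant at most $C(c_*)\eps$. For $c_*$ large and $\eps$ small there is a fixed point. We have found $g$, $\lambda_\eps$, $v$ and $P$, all of size $O(\eps)$.

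Next we assemble the flow. Let $\Omega'_\eps=\Omega_g$, and let $\psi_\eps$ be the solution from Proposition~\ref{PropCore}. Since $y_t=\Theta=1+O(\eps)$, the map $(t,s)\mapsto(t+v,s)$ is a $C^1$ diffeomorphism of $I\times S$ onto a closed annulus that surrounds the core. Let $\omega_\eps$ be the image of $[0,2\eps)\times S$. Its outer boundary is analytic, because $\sigma(2\eps)=\eps/4>0$. We define the flow by \eqref{Ansatz} in the core, by \eqref{LayerFlow} in the layer, and as zero outside.

It remains to prove smoothness; here $\eps$ is fixed. Since $\sigma>0$ on $(0,2\eps]$, all $s$-derivatives of $v$ and $P$ are continuous on $(0,2\eps]\times S$. System \eqref{System} expresses $v_t$ and $P_t$ through these derivatives and $a'/a$. Near $t=2\eps$ we have $a'/a=-2\eps(2\eps-t)^{-2}$. By induction on the number of $t$-derivatives, $v$ and $P$ are smooth for $0<t<2\eps$, and each of their derivatives grows at most like a power of $(2\eps-t)^{-1}$. Therefore \eqref{EL} holds classically, and \eqref{LayerFlow} solves \eqref{Reduced} inside the layer.

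As $y_t\ge1/2$, the derivatives of the function $t(x)$ also grow at most like powers of $(2\eps-t)^{-1}$. Every derivative of $h_\eps$ decays faster than any power of $2\eps-t$. Hence all derivatives of $u_\eps$ and $p_\eps$ tend to zero at the outer boundary, and the extension by zero is of class $C^\infty$.

On $\gamma_g$ both $\psi_\eps$ and $t$ vanish, and both gradients point outward. By \eqref{Match} the gradients have the same length. The two functions thus form a $C^1$ function across $\gamma_g$. Since $a=1$ for $t\le\eps$, this function is a weak solution of \eqref{GS} near $\gamma_g$. It is smooth there, and in the core, by elliptic regularity.

The velocity cannot vanish on an open subset of the core. Otherwise $\psi_\eps$ would equal a constant $c_0$ on a disc, and $\Xi_\psi(x,c_0)$ would vanish on this disc and hence for all $x$. Then $\psi_\eps\equiv c_0$ by unique continuation, which is false near $\gamma_g$. This proves (i).

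Assertion (ii) follows from the $O(\eps)$ bounds, Proposition~\ref{PropCore} and the embedding $H^4\subset C^2$. Outside a $C\eps$-neighbourhood of $\gamma$, the velocities and pressures differ from $u_0$ and $p_0$ by $O(\eps)$. Inside it the velocities are bounded and both pressures are $O(\eps)$. This gives (iii). \qed

\subsection{Proof of Theorem~\ref{ThmPlane}}
Let $\tau=0$, $F=0$, and let $G$ be the dihedral group whose invariant functions on the circle are spanned by $\cos n\vartheta$, $n=0,m,2m,\dots$. Let $J_n$ be the Bessel functions. Denote by $j_{1,1}\approx3.83$ the first positive zero of $J_1$, and by $j_{0,2}\approx5.52$ the second positive zero of $J_0$. Both $J_0$ and $J_1$ are negative between these two numbers. For $k\in(j_{1,1},j_{0,2})$ put
\[
 B(\psi)=\frac12+\frac{kJ_0(k)}{J_1(k)}\,\psi-\frac{k^2}2\psi^2,\qquad
 \psi_0=\frac{J_0(k)-J_0(k\rho)}{kJ_1(k)} .
\]
This is a sheet flow in the unit disc with $q=1$ and $\cL=\Delta+k^2$. We regard $k$ as the parameter.

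The equation $(kJ_n')'=(n^2/k-k)J_n$ shows that $J_n$ and $J_n'$ are positive on $(0,n]$. Since $k<6\le m$, condition (N1) holds. With $\beta_n(k)=kJ_n'(k)/J_n(k)$, formula \eqref{Radial} becomes
\[
 \mu_n=\beta_n-\beta_1,\qquad \beta_1=kJ_0/J_1-1 .
\]
We have $\mu_m\to-\infty$ as $k\downarrow j_{1,1}$, and $\mu_m\to\beta_m(j_{0,2})+1>0$ as $k\uparrow j_{0,2}$. Hence $\mu_m(k_*)=0$ for some $k_*$ in the interval. The Riccati equation $k\beta_n'=n^2-k^2-\beta_n^2$ gives
\[
 k_*\mu_m'(k_*)=m^2-1\ne0 .
\]
The other multipliers do not vanish at $k_*$. For $n>m$ we have $\mu_n>\mu_m$, because
\[
 k(J_n'J_m-J_nJ_m')=(n^2-m^2)\int_0^kJ_n(\rho)J_m(\rho)\,\frac{d\rho}\rho>0 .
\]
Also $\mu_0=1-k(J_1/J_0+J_0/J_1)\le1-2k<0$.

Let $\cP^\circ(g,k)$ be the boundary pressure of Proposition~\ref{PropCore} for the curve $\rho=1+g(\vartheta)$. Then $\cP^\circ(0,k)=0$. Since $\mu_n=n+O(1)$, the operator $D_g\cP^\circ(0,k_*)$ has kernel spanned by $\cos m\vartheta$, and its range is the orthogonal complement of this function. The mixed derivative $\partial_kD_g\cP^\circ(0,k_*)\cos m\vartheta=\mu_m'(k_*)\cos m\vartheta$ is not in the range. These are the hypotheses of the Crandall--Rabinowitz theorem \cite{CR}, which gives zeros of $\cP^\circ$ of the form
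\[
 g_\eta=\eta\cos m\vartheta+o(\eta),\qquad k_\eta=k_*+o(1),\qquad \eta\to0 .
\]
By \cite{KN} they define sheet flows.

To verify (N2), let $\dot g$ range over the invariant functions orthogonal to $\cos m\vartheta$. Since $\partial_k\cP^\circ(0,k)=0$, the operator
\[
 (\dot g,\dot k)\mapsto D_g\cP^\circ(g_\eta,k_\eta)\dot g+\dot k\,\eta^{-1}\partial_k\cP^\circ(g_\eta,k_\eta)
\]
converges in norm, as $\eta\to0$, to the isomorphism
\[
 (\dot g,\dot k)\mapsto D_g\cP^\circ(0,k_*)\dot g+\dot k\,\mu_m'(k_*)\cos m\vartheta .
\]
So the sheet flow is nondegenerate for small $\eta\ne0$.

Fix such an $\eta$ and apply Theorem~\ref{ThmSmooth}. The streamlines in the layer are invariant curves within $C\eps$ of $\gamma$. An invariant circle is centred at the origin, whereas $|x|$ is not constant on $\gamma$. For small $\eps$ none of these streamlines is a circle. \qed

\subsection{Proof of Theorem~\ref{ThmSpace}}
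System \eqref{Reduced} implies the identity
\begin{equation}\label{Momentum}
 \dv(r\,u_1\bar u)+\partial_1(rp)=\tau(u_3^2+p).
\end{equation}

\emph{Necessity.} Consider a smooth solution with $\tau>0$ supported in $\{|x|\le2\}$, and normalize $p$ to vanish outside this disc. Integrating \eqref{Momentum} gives $\int(u_3^2+p)\,dx=0$. Next, multiply $\bar u\cdot\nabla u_2+\partial_2p=0$ by $x_2$ and integrate, using $\dv\bar u=-\tau u_1/r$. The two identities together yield
\[
 \int u_3^2\,dx=\int u_2^2\,dx-\tau\int r^{-1}x_2u_1u_2\,dx .
\]
In the limit $u_2=V\cos\vartheta$ and $u_3=W$, which gives \eqref{Tension}.

\emph{Reduction to regular columns.} By a diagonal argument it suffices to treat a set of columns that is dense among those satisfying $V\ge0$ and \eqref{Tension}. We take $V=\rho V_1(\rho^2)$ and $W=W_1(\rho^2)$ with polynomials $V_1$, $W_1$ such that $V_1>0$ on $[0,1]$ and $W_1(0)\neq0$.

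Put $\omega=V'+V/\rho$, and let $\chi_n\sim\rho^n$ solve
\begin{equation}\label{ChiEq}
 \chi''+\frac{\chi'}\rho-\frac{n^2}{\rho^2}\chi=\frac{\omega'}V\chi .
\end{equation}
The zeros of $\chi_0$ are isolated. Replacing $V(\rho)$ by $V(l\rho)$ with $l\le1$ close to $1$ replaces $\chi_0(\rho)$ by $\chi_0(l\rho)$, so we may assume that $\chi_0(1)\ne0$. Finally we multiply $W$ by a constant to restore \eqref{Tension}. This constant tends to $1$ when a nonzero column is approximated. The zero column is a limit of small multiples of any regular one.

\emph{The straight column.} Define
\[
 \psi_0(\rho)=-\int_\rho^1V\,d\rho',\qquad p_0(\rho)=-\int_\rho^1V^2\,\frac{d\rho'}{\rho'} .
\]
As a function of $\rho^2$, $\psi_0$ is a polynomial with positive derivative on $[0,1]$. Hence the relations $F_*(\psi_0)=W$ and $B_*(\psi_0)=p_0+\frac12(V^2+W^2)$ define analytic functions near $[\psi_0(0),0]$. We extend them smoothly to $\R$ and introduce two parameters:
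\[
 F=(1+\lambda_2)F_*,\qquad B=B_*+\lambda_1+\tfrac12\big((1+\lambda_2)^2-1\big)F_*^2 .
\]
For $\tau=0$, equation \eqref{GS} does not depend on $\lambda$. It is solved by $\psi_0$, with pressure $p_0+\lambda_1$, and $\cL=\Delta-\omega'/V$.

Let $G$ be generated by the reflection $x_2\mapsto-x_2$. The function $V$ solves \eqref{ChiEq} with $n=1$, and for $n\ge2$
\[
 \big(\rho(\chi_n'V-\chi_nV')\big)'=(n^2-1)\chi_nV/\rho .
\]
So $\chi_n/V$ is positive and has positive derivative on $(0,1]$. This proves (N1), and by \eqref{Radial} it shows that $\mu_n>0$ for $n\ge2$.

\emph{Bending.} Let $\cP^\circ(g,\lambda,\tau)$ be the boundary pressure for the curve $\rho=1+g(\vartheta)$, where $g$ contains only the modes $\cos n\vartheta$ with $n\ge2$. Let $\Pi$ be the orthogonal projection onto $\cos\vartheta$. The derivative of $(1-\Pi)\cP^\circ$ with respect to $(g,\lambda_1)$ at the origin is an isomorphism onto $\ker\Pi$. We can therefore solve $(1-\Pi)\cP^\circ=0$ for $(g,\lambda_1)$ as smooth functions of $(\lambda_2,\tau)$, and these functions vanish for $\tau=0$. The remaining boundary pressure is $A(\lambda_2,\tau)\cos\vartheta$.

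Integrating \eqref{Momentum} over $\Omega_g$, we find
\[
 A\int_{\gamma_g}r\nu_1\cos\vartheta\,d\ell=\tau\int_{\Omega_g}(u_3^2+p)\,dx .
\]
For $\tau=0$ the integral on the left equals $\pi$. Also $\int_0^1p_0\,\rho\,d\rho=-\frac12\int_0^1V^2\rho\,d\rho$. Hence $A=\tau A_1$ with a smooth function $A_1$, and
\[
 A_1(\lambda_2,0)=\int_0^1\big(2(1+\lambda_2)^2W^2-V^2\big)\rho\,d\rho .
\]
By \eqref{Tension}, $A_1(0,0)=0$, while $\partial_{\lambda_2}A_1(0,0)>0$. The implicit function theorem gives $\lambda_2=O(\tau)$ with $A=0$. By \cite{KN} we obtain a sheet flow for each small $\tau>0$, and it tends to the column as $\tau\to0$.

This sheet flow is nondegenerate. Indeed, the derivative of $(1-\Pi)\cP^\circ$ in $(g,\lambda_1)$ is still invertible. The Schur complement of this block in the full derivative is $\partial_{\lambda_2}A=\tau\,\partial_{\lambda_2}A_1\ne0$. Applying Theorem~\ref{ThmSmooth} with $\eps$ small enough, depending on $\tau$, proves (i).

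\emph{Properties of the rings.} The support is a solid torus with analytic boundary by Theorem~\ref{ThmSmooth}(i). In the core the stream function is $C^2$-close to the radial function $\psi_0$. So it has exactly one critical point $x_*$, which is a nondegenerate minimum. Since $W(0)\neq0$, we have $u_3(x_*)\ne0$. In the layer $\bar u\neq0$. Thus $u$ has no zeros inside the torus.

Suppose that $u\cdot\nabla p\equiv0$. Then $p$ is constant on each small closed streamline of $\bar u$ around $x_*$, and has a critical point inside it. Hence $\nabla p(x_*)=0$. But \eqref{Reduced} gives $\nabla p(x_*)=\tau r^{-1}u_3^2e_1\ne0$. This contradiction proves (ii). \qed

\begin{thebibliography}{99}

\bibitem{CLS} R. Caflisch, M. C. Lombardo, M. Sammartino. Vortex layers of small thickness. Comm. Pure Appl. Math. 73 (2020), 2104--2179.

\bibitem{CS} A. Choffrut, L. Sz\'ekelyhidi Jr. Weak solutions to the stationary incompressible Euler equations. SIAM J. Math. Anal. 46 (2014), 4060--4074.

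\bibitem{CLV} P. Constantin, J. La, V. Vicol. Remarks on a paper by Gavrilov: Grad--Shafranov equations, steady solutions of the three dimensional incompressible Euler equations with compactly supported velocities, and applications. Geom. Funct. Anal. 29 (2019), 1773--1793.

\bibitem{CR} M. G. Crandall, P. H. Rabinowitz. Bifurcation from simple eigenvalues. J. Funct. Anal. 8 (1971), 321--340.

\bibitem{DEP} M. Dom\'inguez-V\'azquez, A. Enciso, D. Peralta-Salas. Piecewise smooth stationary Euler flows with compact support via overdetermined boundary problems. Arch. Ration. Mech. Anal. 239 (2021), 1327--1347.

\bibitem{DJ} M.-L. Dubreil-Jacotin. Sur la d\'etermination rigoureuse des ondes permanentes p\'eriodiques d'ampleur finie. J. Math. Pures Appl. 13 (1934), 217--291.

\bibitem{DR} J. Duchon, R. Robert. Global vortex sheet solutions of Euler equations in the plane. J. Differential Equations 73 (1988), 215--224.

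\bibitem{EFR} A. Enciso, A. J. Fern\'andez, D. Ruiz. Smooth nonradial stationary Euler flows on the plane with compact support. arXiv preprint, 2024.

\bibitem{EFRS} A. Enciso, A. J. Fern\'andez, D. Ruiz, P. Sicbaldi. A Schiffer-type problem for annuli with applications to stationary planar Euler flows. Duke Math. J. 174 (2025).

\bibitem{Gav} A. V. Gavrilov. A steady Euler flow with compact support. Geom. Funct. Anal. 29 (2019), 190--197.

\bibitem{Gol} Yu. Golovaty. 2D Schr\"odinger operators with singular potentials concentrated near curves. arXiv:2007.10761.

\bibitem{GPS} J. G\'omez-Serrano, J. Park, J. Shi. Existence of non-trivial non-concentrated compactly supported stationary solutions of the 2D Euler equation with finite energy. arXiv preprint, 2021.

\bibitem{GPSY} J. G\'omez-Serrano, J. Park, J. Shi, Y. Yao. Symmetry in stationary and uniformly rotating solutions of active scalar equations. Duke Math. J. 170 (2021), 2957--3038.

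\bibitem{HN} F. Hamel, N. Nadirashvili. Circular flows for the Euler equations in two-dimensional annular domains, and related free boundary problems. J. Eur. Math. Soc. 25 (2023), 323--368.

\bibitem{JX} Q. Jiu, Z. Xin. Smooth approximations and exact solutions of the 3D steady axisymmetric Euler equations. Comm. Math. Phys. 287 (2009), 323--349.

\bibitem{KN} D. Kinderlehrer, L. Nirenberg. Regularity in free boundary problems. Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 4 (1977), 373--391.

\bibitem{Nad} N. Nadirashvili. Liouville theorem for Beltrami flow. Geom. Funct. Anal. 24 (2014), 916--921.

\bibitem{Nis} T. Nishida. A note on a theorem of Nirenberg. J. Differential Geom. 12 (1977), 629--633.

\bibitem{Ruiz1} D. Ruiz. Symmetry results for compactly supported steady solutions of the 2D Euler equations. Arch. Ration. Mech. Anal. 247 (2023), Paper No. 40.

\bibitem{Ruiz2} D. Ruiz. Nonsymmetric sign-changing solutions to overdetermined elliptic problems in bounded domains. arXiv preprint, 2022.

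\bibitem{Wh} M. H. Wheeler. Non-symmetric solutions to an overdetermined problem for the Helmholtz equation in the plane. arXiv preprint, 2025.

\end{thebibliography}
\end{document}
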